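\documentclass[10pt,reqno,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mM}{\mathcal M}
\newcommand{\mX}{\mathcal X}
\newcommand{\mY}{\mathcal Y}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Lm}{\Lambda}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title{On ergoregions of nearly spherical relativistic stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

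\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We construct stationary, asymptotically flat solutions of the Einstein-Euler equations describing a rigidly rotating ball of fluid with an ergoregion and no horizon. They exist for every small angular velocity $\Om\neq0$. At constant density $\rho_0$ the ergoregion is a solid torus, which appears when the central pressure passes $(8\pi/9+o(1))\rho_0^2/\Om^2$. The main step is to show that the radius of convergence of the slow rotation expansion stays bounded below as the central pressure tends to infinity. For this we fix the free boundary by a radial change of variable and work in weighted non-isotropic Sobolev spaces.

\tableofcontents

\section{Introduction and main results}

An ergoregion is a part of a stationary spacetime where the dragging of inertial frames is so strong that no observer can remain at rest with respect to infinity. Rotating black holes have one. Numerical computations have indicated for fifty years that a rotating star can have one too. In this paper we prove that such stars, often called ergostars, exist as exact solutions of Einstein's equations.

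In units $G=c=1$, let the energy density $\rho$ and the pressure $p$ of a perfect fluid be related by
\begin{equation}\label{eos}
\rho=\rho_0+\alpha p,\qquad \rho_0>0,\quad \alpha\ge0,\qquad n:=1+\alpha .
\end{equation}
The homogeneous star is $\alpha=0$, stiff matter is $\alpha=1$, and the bag model of quark matter is $\alpha=3$. Let $(r,\theta,\varphi)$ be polar coordinates on $\R^3$, let $s=\log r$, and consider metrics
\begin{equation}\label{metric}
g=-e^{2U}dt^2+e^{-2U}\big[W^2(d\varphi-\omega\,dt)^2+e^{2Z}(ds^2+d\theta^2)\big],\qquad W=e^b\sin\theta,
\end{equation}
where $U,b,\omega,Z$ depend on $(s,\theta)$. We call $g$ a \emph{star} with angular velocity $\Om$ if the following holds.
\begin{itemize}
\item It solves Einstein's equations on $\R\times\R^3$, with the fluid \eqref{eos} in a region $\{s<h(\theta)\}$, $h\in C^1$, and vacuum outside. The fluid moves along $\pa_t+\Om\pa_\varphi$, with $p>0$ inside and $p=0$ on the surface.
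\item Its Cartesian components are in $W^{2,\ell}_{\rm loc}$ for all $\ell<\infty$, and are smooth off the surface.
\item After a constant rescaling of $r$, they differ from those of the Minkowski metric by $O(r^{-1})$, with $j$-th derivatives $O(r^{-1-j})$.
\end{itemize}
A star has no horizon, since its lapse $e^U$ is bounded below and its spatial metric is uniformly equivalent to the Euclidean one. Put
\[
F:=We^{-2U},\qquad v:=F(\Om-\omega).
\]
Thus $v$ is the speed of the fluid relative to observers with no angular momentum. The \emph{ergoregion} is
\[
\mE:=\{g(\pa_t,\pa_t)>0\}=\{|F\omega|>1\}\subset\R^3 .
\]

Toroidal ergoregions in homogeneous stars were computed by Butterworth and Ipser \cite{BI}, and studied in the slow rotation approximation by Schutz and Comins \cite{SC}. See the book \cite{MAKNP} for accurate computations, which include a limiting sequence with infinite central pressure, \cite{TRSSU} for compressible models, and \cite{AA} for collisionless matter. Horizonless ergoregions are the setting of the instability found by Friedman \cite{Friedman} and proved for scalar waves by Moschidis \cite{Moschidis}. On the rigorous side, rotating fluid stars were constructed near the Newtonian limit by Heilig \cite{Heilig} and Makino \cite{Makino}; see \cite{AKR} for a weak field result with collisionless matter. In strong fields, Hartle's expansion in $\Om$ \cite{Hartle} was integrated numerically for homogeneous stars in \cite{CM}, and Mars, Reina and Vera \cite{MRV} proved existence and uniqueness of its terms up to order two. We know of no published existence proof for a star with an ergoregion.

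Our first theorem provides one.

\begin{theorem}\label{thm.ergo}
Let $\rho_0>0$, $\alpha\ge0$. There exist $p_*,\Om_*,C>0$ such that, for every $p_c\in[p_*,\infty)$ and every $|\Om|<\Om_*$, there is a star with central pressure $p_c$ and angular velocity $\Om$. These stars have the following properties.

$(i)$ One has $\|h\|_{C^1}\le C\Om^2$, the mass $M$ and the angular momentum $J$ satisfy $|J|\le C|\Om|M^2$, and $\mE$ is contained in the fluid.

$(ii)$ Let $\alpha<1$ and $\nu:=(1-\alpha)/(1+\alpha)$. There is $K>0$ such that, given $\e\in(0,1)$, for all sufficiently small $|\Om|$,
\[
\mE\ne\emptyset\ \text{ if }\ \Om^2p_c^{\nu}\ge(1+\e)K,\qquad\quad
\mE=\emptyset\ \text{ if }\ \Om^2p_c^{\nu}\le(1-\e)K .
\]

$(iii)$ If $\alpha=0$, then $K=8\pi\rho_0^2/9$, and $\mE$ is either empty or an open solid torus.

$(iv)$ If $\alpha\ge1$, then $\mE=\emptyset$.
\end{theorem}

So an ergoregion forces no lower bound on the spin $J/M^2$ or on the oblateness of a star. The stars in $(ii)$ satisfy the weak and strong energy conditions. Like the models of \cite{BI,SC}, they have sound speed $\alpha^{-1/2}>1$, and at large $p_c$ they violate the dominant energy condition in the core. By $(iv)$, the speed of light is the exact threshold within our family. We make no claim about rapid rotation or about stability.

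Theorem \ref{thm.ergo} rests on a uniform convergence result. For $q\in(0,\infty)$, let $U_0$ and $b_0$ describe the static spherical star with central pressure $q$ and surface $s=0$. The value $q=\infty$ denotes the singular static solution, which for $\alpha=0$ is the Buchdahl limit.

\begin{theorem}\label{thm.series}
There exist $q_*,\Om_*,C>0$ such that, for every $q\in[q_*,\infty]$, the static solution extends to a family $g_{q,\Om}$, $|\Om|<\Om_*$, with the following properties.

$(i)$ After a radial change of variable sending the surface to a sphere, the functions $U-U_0$, $b-b_0$, $h$, and $v$ in the fluid, are sums of uniformly convergent power series in $\Om$, with $j$-th coefficient bounded by $C^j$. The first three are even in $\Om$, and $v$ is odd.

$(ii)$ For $q<\infty$, $g_{q,\Om}$ is a star, and its central pressure satisfies $|p_c/q-1|\le C\Om^2$.

$(iii)$ As $q\to\infty$, $g_{q,\Om}\to g_{\infty,\Om}$ locally uniformly in $r>0$. The limit has all the properties of a star except at $r=0$, where the pressure is infinite. If $\alpha<1$, it has an ergoregion for every $\Om\ne0$.

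The constants $\Om_*,C$ are independent of $q$.
\end{theorem}

These results go beyond \cite{Heilig,Makino,MRV} in three respects:
\begin{itemize}
\item the field is not weak, and in fact the central redshift is unbounded along the family;
\item the whole series in $\Om$ is controlled, and its sum is an exact solution;
\item the radius of convergence is uniform up to the singular solution.
\end{itemize}
The last one is what produces the ergoregion. A perturbation result around one regular static star cannot do so, because $\pa_t$ stays timelike under small perturbations.

\medskip
\emph{Strategy of the proof}.
We adapt the method by which Baldi, Julin and La Manna \cite{BJL} study the Dirichlet-Neumann operator of a nearly spherical domain. They fix the domain by a radial displacement that is as regular as the unknown, they add derivatives to the norm only in the tangential directions, and they sum a power series whose radius does not depend on the quantities that are allowed to be large. This suits our problem well. The density jumps at the surface, so that a third normal derivative is not available, while $H^2$ does not control the gradient. One more tangential derivative repairs this, and the free boundary problem becomes an analytic equation (Lemma \ref{lem.analytic}).

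The large quantity here is $q$. As $q\to\infty$, the static star splits into a core, a long self-similar neck and an envelope. We use norms on the cylinder $(s,\theta)$ that do not depend on $q$, with an exponential weight, and we choose the Bernoulli constant so that constant perturbations cancel in the neck, see \eqref{unknowns}. In the fluid, $\Om$ enters the equations only through $v$, which stays small even where $F\Om$ is large. We determine $Z$ from a first order equation, as in \cite{BI,AKR,Makino}. We integrate it along rays starting at the centre, because in this direction the pressure damps any violation of the remaining Einstein equations (Lemma \ref{lem.constraints}).

The uniform bound for the inverse of the linearized operator is proved by the rescaling argument familiar from gluing constructions, see \cite{PR}. For the required Liouville theorem we pass to the gauge of Regge and Wheeler \cite{RW}. This leads to Hartle's equations \cite{Hartle}, which we treat by the maximum principle, in the spirit of \cite{MRV}.

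\medskip
\emph{Organization of the paper}.
Section \ref{sec.spaces} contains the facts we need on function spaces and static stars, with proofs deferred to Section \ref{sec.app}. In Section \ref{sec.fixed} we reduce the field equations and fix the domain. In Section \ref{sec.linear} we invert the linearized operator. Theorems \ref{thm.ergo} and \ref{thm.series} are proved in Section \ref{sec.stars}.

\section{Function spaces and static stars}\label{sec.spaces}

\underline{Non-isotropic spaces}.
We work on the cylinder of points $(\tau,\theta)\in\R\times\mathbb T$, $\mathbb T=\R/2\pi\Z$, divided into the strips $S_j=(j,j+1)\times\mathbb T$. A function is \emph{symmetric} if it is even and $\pi$-periodic in $\theta$. Let
\[
H^{k,1}(S_j):=\{f: f,\ f_\theta\in H^k(S_j)\},\qquad A(S_j):=H^1\big((j,j+1);H^1(\mathbb T)\big).
\]
The former are the spaces of \cite{BJL} with tangential index $1$. For $0<\gamma<1$, let $\mX_\gamma$ and $\mY_\gamma$ be the spaces of symmetric functions with finite norms
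\[
\|f\|_{\mX_\gamma}:=\sup_j e^{\gamma|j|}\|f\|_{H^{2,1}(S_j)},\qquad
\|f\|_{\mY_\gamma}:=\sup_j e^{\gamma|j|}\|f\|_{H^{0,1}(S_j)} .
\]
On $\{\tau<0\}$ we define $\mA^-_\gamma$ and $\mY^-_\gamma$ in the same way, from $A(S_j)$ and $H^{0,1}(S_j)$. We also use the weak norm $[f]_\gamma:=\sup_je^{\gamma|j|}\|f\sin^2\theta\|_{L^2(S_j)}$. Fix a smooth function $\chi_-(\tau)$, equal to $1$ for $\tau\le3$ and to $0$ for $\tau\ge4$, and put $\hat\mX_\gamma:=\mX_\gamma\oplus\R\chi_-$. Finally, let $\Delta_k:=\pa_\tau^2+\pa_\theta^2+k\cot\theta\,\pa_\theta$, and
\[
\mM_1:=\Delta_1+\pa_\tau,\qquad \mM_2:=\Delta_2+2\pa_\tau,\qquad \mM_3:=\Delta_3+\pa_\tau-2 .
\]

\begin{lemma}\label{lem.tools}
Let $0<\gamma<1$ and $k\in\{1,2,3\}$.

$(i)$ \emph{Products}. $A(S_j)$ is a Banach algebra. It contains $H^{1,1}(S_j)$, and it is compactly embedded in $C^0(\overline{S_j})$. Its elements, and the bounded functions of $\tau$, are multipliers of $H^{0,1}(S_j)$.

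$(ii)$ \emph{Axis}. For symmetric $f$, one has $\|\cot\theta f_\theta\|_{H^{0,1}(S_j)}\le C\|f\|_{H^{2,1}(S_j)}$.

$(iii)$ \emph{Elliptic estimate}. For $f\in\mX_\gamma$ and $\e>0$,
\[
\|f\|_{\mY_\gamma}+\|\nabla f\|_{\mY_\gamma}\le\e\|f\|_{\mX_\gamma}+C_\e[f]_\gamma,\qquad
\|f\|_{\mX_\gamma}\le C\big(\|\Delta_kf\|_{\mY_\gamma}+[f]_\gamma\big).
\]

$(iv)$ \emph{Flat operators}. The maps $\mM_1,\mM_2:\hat\mX_\gamma\to\mY_\gamma$ and $\mM_3:\mX_\gamma\to\mY_\gamma$ are isomorphisms. A symmetric solution of $\mM_kf=0$ whose $H^{2,1}(S_j)$ norms are $O(e^{\gamma j})$ on all of $\Z$, or $O(e^{-\gamma j})$ on all of $\Z$, is zero.

$(v)$ \emph{Transport}. If $G\ge0$ is symmetric and $G,G_\theta$ are bounded, then $\pa_\tau+G:\mA^-_\gamma\to\mY^-_\gamma$ is an isomorphism, with inverse bounded in terms of $\gamma$ and these bounds.

$(vi)$ \emph{Barrier}. Let $f\in H^2_{\rm loc}(\R)$ solve $f''+a_1f'=a_0f$, with locally bounded coefficients such that $a_0\ge\max\{0,\frac1{16}+\frac14a_1\}$. If $|f|\le Ce^{\tau/5}$ on $\R$, then $f=0$.
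\end{lemma}

\begin{proof} See the Appendix. \end{proof}

\underline{Static stars}.
A static spherical solution has $\omega=0$, $U=U_0(s)$ and $Z=b=b_0(s)$. We write its variable as $\tau$, and we set
\[
x=U_0',\quad y=b_0',\quad R=e^{b_0-U_0},\quad \sigma=y-x,\quad m=16\pi R^2p,\quad z=4\pi\rho_0R^2 .
\]
Here $R$ is the area radius. The Tolman-Oppenheimer-Volkoff equations read
\begin{equation}\label{tov}
x'+xy=4\pi R^2(\rho+3p),\qquad y'=\tfrac12m-x^2,\qquad y^2-x^2-1=\tfrac12m .
\end{equation}
In the fluid, $4\pi R^2(\rho+3p)=z+\frac{n+2}4m$ and $z'=2\sigma z$, so \eqref{tov} is an autonomous system for $(x,y,z)$. The invariant plane $z=0$ corresponds to the equation of state $\rho=\alpha p$. It contains the equilibria
\[
O=(0,1,0),\qquad P=(x_*,y_*,0),\qquad\text{where}\quad 2y_*=(n+2)x_*>0,\quad y_*^2-2x_*^2=1 .
\]
The following picture is essentially known, see \cite{Makino.spiral,HRU}. We include a proof that covers all $\alpha\ge0$.

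\begin{lemma}\label{lem.static}
$(i)$ For $q<\infty$ there is an orbit leaving $O$ with $m/z\to4q/\rho_0$, at distance $O(e^{2\tau})$ from $O$. For $q=\infty$ there is an orbit leaving $P$ into $z>0$, at distance $O(e^{2\tau/5})$ from $P$. Each of them reaches $m=0$. Let this happen at $\tau=0$, continue by the vacuum equations, and normalize $U_0(+\infty)=0$. Then $x=O(e^{-\tau})$ at $+\infty$, and
\begin{equation}\label{bounds}
0<x\le2,\quad 1\le y\le3\quad\text{on }\R,\qquad\quad 0\le m\le8,\quad z\le\tfrac32e^{2\tau/5}\quad\text{for }\tau\le0 .
\end{equation}

$(ii)$ In the plane $z=0$, the orbit $\mB$ leaving $O$ into $m>0$ tends to $P$. The bounds on $x,y,m$ in \eqref{bounds} hold on $\mB$ and at $P$.

$(iii)$ The solutions in $(i)$ depend continuously on $q\in(0,\infty]$, locally uniformly in $\tau$. As $q\to\infty$, suitable translates converge to $\mB$, uniformly with weight $e^{-2\tau}$ on each half line $(-\infty,T]$. If $q_i\to\infty$ and $\tau_i\to-\infty$, a subsequence of the translates by $\tau_i$ converges locally uniformly to $O$, to $P$, or to a translate of $\mB$.

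$(iv)$ If $\alpha=0$, then $x'=x(2\sigma-x)$ in the fluid, and $\sigma=1$ on $\mB$.
\end{lemma}

\begin{proof} See the Appendix. \end{proof}

\section{Reduction to a fixed domain}\label{sec.fixed}

\underline{Field equations}.
We regard $U,b,\omega,Z$ as symmetric functions of $(s,\theta)\in\R\times\mathbb T$. In \eqref{Ek}--\eqref{def.f} the operators $\nabla$ and $\Delta_k$ act in these variables, and
\[
\pa:=\tfrac12(\pa_s-i\pa_\theta),\qquad a:=e^{2Z-2U},\qquad \mu:=\frac{\rho+p}{1-v^2},
\]
with $\rho=p=\mu=0$ in vacuum. For rigid rotation, Euler's equations reduce to Bernoulli's law
\begin{equation}\label{bernoulli}
\rho+p=\rho_0+np=\rho_0\,e^{n(\kappa-U)}(1-v^2)^{-n/2}
\end{equation}
in the fluid, where $\kappa$ is a constant. Its differential is
\begin{equation}\label{euler}
dp=-\mu(1+v^2)\,dU+\mu v^2\,dW/W-\mu vF\,d\omega .
\end{equation}
Off the axis, Einstein's equations for \eqref{metric} are $E_0=E_1=E_2=E_3=Q=0$ (see \cite{BI,BGSM}), where
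\begin{equation}\label{Ek}
\begin{aligned}
E_0&:=\Delta_0Z+|\nabla U|^2-\tfrac34F^2|\nabla\omega|^2-8\pi a(p+\mu v^2),\\
E_1&:=\Delta_1U+\nabla b\cdot\nabla U-\tfrac12F^2|\nabla\omega|^2-4\pi a\big(\mu(1+v^2)+2p\big),\\
E_2&:=\Delta_2b+|\nabla b|^2-1-16\pi ap,\\
E_3&:=\Delta_3\omega+\nabla(3b-4U)\cdot\nabla\omega+16\pi a\mu(\Om-\omega),\\
Q&:=\pa^2W-2\,\pa Z\,\pa W+2W(\pa U)^2-\tfrac12WF^2(\pa\omega)^2 .
\end{aligned}
\end{equation}
The complex quantity $Q$ represents the trace-free part of the Ricci tensor in the $(s,\theta)$ plane. The Bianchi identity takes the form
\begin{equation}\label{bianchi}
4\bar\pa Q+2E_0\,\pa W=(\pa-2\pa Z)(WE_2)+4WE_1\,\pa U-WF^2E_3\,\pa\omega .
\end{equation}
To check it, note that $\Delta_0W=W(E_2+16\pi ap)$, and that the first two terms of $E_1$ and $E_3$ are $W^{-1}\dv(W\nabla U)$ and $(WF^2)^{-1}\dv(WF^2\nabla\omega)$. Then apply
\[
4\bar\pa\big(w(\pa\phi)^2\big)=2\,\pa\phi\,\dv(w\nabla\phi)-|\nabla\phi|^2\pa w
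\]
to $(w,\phi)=(W,U)$ and $(WF^2,\omega)$, and use $\pa(WF^2)=3F^2\pa W-4WF^2\pa U$ and \eqref{euler}.

Assume $b_s>0$, so that $\nabla W\ne0$. We replace $Z$ by the unknown $Y$ defined by
\[
e^Z=|\nabla W|\,e^Y,
\]
and we put
\[
\Theta:=\frac W{\pa W}=\frac{2\sin\theta}{b_s\sin\theta-i(\cos\theta+b_\theta\sin\theta)},\qquad
G:=8\pi ap\,\re\Theta .
\]
Note that $G\ge0$ where $p\geq0$. Since $\pa^2W=\pa_s\pa W-\frac14\Delta_0W=-i\pa_\theta\pa W+\frac14\Delta_0W$, one has
\begin{equation}\label{Qsplit}
Q/\pa W=-E_4+if-\tfrac14\bar\Theta E_2,
\end{equation}
where
\begin{equation}\label{def.f}
\begin{aligned}
E_4&:=Y_s-\re\big\{\Theta\big[2(\pa U)^2-\tfrac12F^2(\pa\omega)^2-4\pi ap\big]\big\},\\
f&:=Y_\theta+\im\big\{\Theta\big[2(\pa U)^2-\tfrac12F^2(\pa\omega)^2+4\pi ap\big]\big\}.
\end{aligned}
\end{equation}
The \emph{reduced system} is $E_1=E_2=E_3=E_4=0$.

\begin{lemma}\label{lem.constraints}
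Let $U,b,\omega\in C^1\cap H^2_{\rm loc}$ and $Y\in C^0\cap H^1_{\rm loc}$ solve the reduced system, with $b_s>0$. Let $p\ge0$ be locally Lipschitz and satisfy \eqref{euler} a.e. If $\|f\|_{L^2(S_j)}\to0$ as $j\to-\infty$, then $f=Q=E_0=0$.
\end{lemma}

\begin{proof}
One has $Z\in C^0\cap H^1_{\rm loc}$, hence $\Delta_0W=16\pi apW\in H^1_{\rm loc}$. Thus $\pa W$ and its reciprocal are in $H^2_{\rm loc}$, and they are multipliers of $H^{\pm1}_{\rm loc}$. The computation giving \eqref{bianchi} is therefore valid in $H^{-1}_{\rm loc}$. By \eqref{Qsplit}, $Q=if\pa W$, and \eqref{bianchi} says that
\[
i\bar\pa f+4\pi i\,ap\,\Theta f=-\tfrac12E_0 .
\]
The imaginary part is $f_s=-Gf$. Hence $|f|$ is nonincreasing along almost every ray $\theta=\mathrm{const}$, and so $f=0$. Then $Q=0$ and $E_0=0$.
\end{proof}

\underline{Change of variable}.
Fix $q\in[1,\infty]$ and the corresponding static solution. Let
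\[
\kappa_0=U_0(0),\qquad x_0=x(0),\qquad \Lm=e^{2U_0-b_0},\qquad Y_0=-\tfrac12\log(y^2\sin^2\theta+\cos^2\theta).
\]
From now on $\delta:=1/5$. The unknown is
\[
\xi=(\xi_1,\xi_2,\xi_3,\xi_4)\in\bX:=\hat\mX_\delta\times\hat\mX_\delta\times\mX_\delta\times\mA^-_\delta,
\]
and $c_1,c_2$ denote the coefficients of $\chi_-$ in $\xi_1,\xi_2$. Let $\chi\in C_c^\infty(-2,2)$, with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. We define, in this order,
\begin{equation}\label{unknowns}
\begin{gathered}
n(\kappa-\kappa_0)=(n+2)c_1-2c_2,\qquad b=b_0+\xi_2,\qquad \omega=\Om\chi_--\Lm\xi_3,\qquad Y=Y_0+\xi_4,\\
e^{2U_*}=\tfrac12\Big(e^{2\kappa}+\sqrt{e^{4\kappa}+4W^2(\Om-\omega)^2}\Big),\\
\eta=\chi\,(U_*-\kappa_0-\xi_1)/x_0,\qquad U=U_0+\xi_1+x_0\eta .
\end{gathered}
\end{equation}
These functions of $(\tau,\theta)$ are the values of the physical fields at the point $(s,\theta)$, where
\[
s=\tau+\eta(\tau,\theta).
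\]
Accordingly, in \eqref{Ek}, \eqref{def.f} and in the definition of $Z$, we replace $\pa_s$ and $\pa_\theta$ by
\[
(1+\eta_\tau)^{-1}\pa_\tau\qquad\text{and}\qquad \pa_\theta-\eta_\theta(1+\eta_\tau)^{-1}\pa_\tau .
\]
We define the matter terms by \eqref{bernoulli} for $\tau<0$, and as zero for $\tau>0$.

This is consistent for small real $(\xi,\Om)$. Indeed, $e^{2U}(1-v^2)=e^{2U}-W^2(\Om-\omega)^2e^{-2U}$ is increasing in $U$, and it equals $e^{2\kappa}$ at $U=U_*$. So the pressure given by \eqref{bernoulli} has the sign of $U_*-U$. For $|\tau|\le1$ one has $U_*-U=\kappa_0-U_0(\tau)$. For $\tau\le-1$ one has $\kappa>U$ by smallness. Hence $p>0$ for $\tau<0$, and $p=0$ at $\tau=0$.

Let $\bY:=\mY_\delta^3\times\mY_\delta^-$, and
\[
\mF_q(\xi,\Om):=\big(E_1,\ E_2,\ -\Lm^{-1}E_3,\ E_4|_{\tau<0}\big).
\]

\begin{lemma}\label{lem.analytic}
There exist $\e_0,C>0$, independent of $q\in[1,\infty]$, such that $\mF_q$ extends to a holomorphic map of the complex ball $\|\xi\|_\bX+|\Om|<\e_0$ into $\bY$, bounded by $C$. Moreover $\mF_q(0,0)=0$.
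\end{lemma}

\begin{proof}
By Lemma \ref{lem.static}, the functions $x,y,m$, $\Lm'/\Lm$, and $z$ on $\tau<0$, are bounded and Lipschitz, uniformly in $q$. On $[-2,4]$, also $U_0,b_0,1/x$ are uniformly bounded. By Lemma \ref{lem.tools}$(i)$, $H^{2,1}(S_j)$ is an algebra, so $\eta\in H^{2,1}$ depends analytically on $(\xi,\Om)$. Next,
\begin{equation}\label{F.formula}
F=\Lm^{-1}\sin\theta\;e^{(b-b_0)-2(U-U_0)},
\end{equation}
so the factor $\Lm^{-1}$ cancels in $v$ on $\tau<0$, and in $F\nabla\omega$ outside $[3,4]$. The denominator of $\Theta$ is bounded below because $y\ge1$.

Hence every term of $\mF_q$ is an analytic function, with uniformly controlled coefficients, of the quantities $\xi_k,\nabla\xi_k$ $(k\le3)$, $\xi_4,\eta,\nabla\eta\in A(S_j)$, multiplied by at most one factor in $H^{0,1}(S_j)$. This last factor is a second derivative or a term of the form $\cot\theta\,\pa_\theta(\cdot)$. Lemma \ref{lem.tools}$(i)$, $(ii)$ give convergent power series on each strip, uniformly in $j$ and $q$.

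It remains to check the weight. The only variables that do not carry it are $c_1,c_2$, in the region $\tau\le-2$, where $\eta=0$. They enter through \eqref{F.formula}, always multiplied by $\xi_3$ or $\nabla\xi_3$, and through
\begin{equation}\label{cancel}
\begin{aligned}
16\pi a(\rho+p)&=(4z+nm)(1-v^2)^{-n/2}\exp\big(2(Z-b_0)-(n+2)\xi_1+n(\kappa-\kappa_0)\big),\\
4\pi a\rho_0&=z\exp\big(2(Z-b_0)-2\xi_1\big).
\end{aligned}
\end{equation}
Now $Z-b_0$ is $\xi_2+\xi_4$ plus a function of $\nabla\xi_2$ that vanishes at zero. By the choice of $\kappa$, the constants cancel in the first exponent. In the second line, $z\le\frac32e^{2\delta\tau}$.
\end{proof}

\section{Uniform linear estimates}\label{sec.linear}

Let $L_q:=\pa_\xi\mF_q(0,0)$. A dot denotes a first variation, so that
\[
n\dot\kappa=(n+2)c_1-2c_2,\qquad \dot\eta=\chi(\dot\kappa-\xi_1)/x_0 .
\]
The components of $L_q\xi$ are
\begin{equation}\label{L}
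\begin{aligned}
&(1-\chi+\chi x/x_0)\,\Delta_1\xi_1+k_1\xi_4+\dots,\\
&\Delta_2\xi_2+(\chi y/x_0)\,\Delta_2\xi_1+k_2\xi_4+\dots,\\
&\Delta_3\xi_3+y\,\pa_\tau\xi_3-\big[1+(y-2x)^2+8\pi R^2(\rho+p)\big]\xi_3,\\
&\pa_\tau\xi_4+G\xi_4+\dots
\end{aligned}
\end{equation}
Here $G,\rho,p$ are those of the static solution, and $k_1,k_2$ are bounded functions of $\tau$ supported in $\tau\le0$. The omitted terms have order at most one in $\xi_1,\xi_2$, or are multiples of $c_1,c_2$. The third line follows from $\Lm'/\Lm=2x-y$ and \eqref{tov}.

On the backgrounds $O$, $P$ and $\mB$ we define $L$ by the same linearization. In these cases the fluid fills the whole cylinder, and $z=\chi=c_1=c_2=0$.

\begin{lemma}\label{lem.liouville}
$(a)$ If $\xi\in\bX$ and $L_\infty\xi=0$, then $\xi=0$.

$(b)$ On the background $P$ or $\mB$, let $\xi$ be a symmetric solution of $L\xi=0$ whose norm in $H^{2,1}(S_j)^3\times A(S_j)$ is at most $Ce^{\delta j}$ for all $j\in\Z$. Then $\xi=0$.
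\end{lemma}

\begin{proof}
\emph{First step}. We show that $\xi_3=0$. Expand it in the eigenfunctions of $\pa_\theta^2+3\cot\theta\,\pa_\theta$. By \eqref{L}, each coefficient solves an equation as in Lemma \ref{lem.tools}$(vi)$, with $a_1=y\le3$ and $a_0\ge1$. Hence it vanishes.

\medskip
\emph{Second step}. We recover all the linearized Einstein equations. In case $(a)$, extend $\xi_4$ to $\tau>0$ by solving $\dot E_4=0$; it stays bounded in $A(S_j)$.

For any field, the variation at fixed $s$ is the variation at fixed $\tau$ minus $\dot\eta$ times the $\tau$-derivative of the background. Let $u,\beta,\zeta,\dot Y,\dot m$ be the variations at fixed $s$ of $U,b,Z,Y,16\pi ap$. Then
\begin{equation}\label{eulerian}
\begin{gathered}
u=\xi_1+(x_0-x)\dot\eta,\qquad \beta=\xi_2-y\dot\eta,\qquad
d:=\zeta-\beta=\dot Y+\frac{y\beta_\tau\sin^2\theta+\beta_\theta\sin\theta\cos\theta}{y^2\sin^2\theta+\cos^2\theta},\\
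\dot m=2m\zeta-4(x'+xy)u+16\pi R^2(\rho+p)\dot\kappa .
\end{gathered}
\end{equation}
Since $x$ and $y'$ are Lipschitz, $\beta$ is locally in $H^{2,1}$, and $u,\zeta$ are locally in $A$, also across $\tau=0$. On the axis one has $\Theta=0$ and $Y_0=0$, so $\xi_4$ is constant there, hence zero. Thus $d=0$ on the axis.

In case $(a)$ we need two transmission conditions at $\tau=0$. The variations at fixed $\tau$ of the physical gradients of $U$ and $b$ are continuous in $\tau$. So is that of $ap$, which vanishes at $\tau=0$. It follows that $\dot f$ is continuous in $\tau$ with values in $L^2(\mathbb T)$. Also, $2xu_\tau+\frac12\dot m$ is continuous, because it differs from the variation at fixed $\tau$ of $U_s^2+8\pi ap$ by $\dot\eta\,(x^2+\frac12m)'=2yy'\dot\eta$.

Away from the surface the background is smooth, and we may linearize the identities \eqref{bianchi} and \eqref{Qsplit}. As in Lemma \ref{lem.constraints}, they give $\dot f_\tau=-G\dot f$. By \eqref{cancel}, $\|\dot f\|_{L^2(S_j)}\to0$ as $j\to-\infty$. Hence $\dot f=0$ everywhere, and $\dot Q=\dot E_0=0$ away from the surface.

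The linearizations of $\im Q=0$, of $WE_2-4\re Q=0$, and of $2WE_0-WE_2-4\re Q=0$ are, respectively,
\begin{align}
\beta_{\tau\theta}-\cot\theta\,d_\tau-y\zeta_\theta+2xu_\theta&=0,\label{A}\\
\beta_{\theta\theta}+2\cot\theta\,\beta_\theta-\cot\theta\,\zeta_\theta+y(\zeta_\tau+\beta_\tau)&=2xu_\tau+\tfrac12\dot m,\label{B}\\
d_{\tau\tau}+y\,d_\tau+\mD\zeta&=0,\label{C}
\end{align}
where $\mD:=\pa_\theta^2-\cot\theta\,\pa_\theta$. By \eqref{B}, $\zeta_\tau$ has no jump at $\tau=0$, as a distribution in $\theta$. So the three equations hold in distributions on all of $\R\times(0,\pi)$.

\medskip
\emph{Third step}. We show that $u,\beta,\zeta$ depend only on $\tau$. Define $\Phi$ by
\[
\Phi(\tau,\tfrac\pi2)=0,\qquad \Phi_\theta=\sin\theta\int_{\pi/2}^\theta\frac{d(\tau,\theta')}{\sin\theta'}\,d\theta',
\]
so that $\mD\Phi=d$. Since $d$ is locally in $A$ and vanishes on the axis, $\Phi_\theta/\sin\theta$ and $\Phi_{\theta\theta}$ belong to $H^1_{\rm loc}(\R;C^0[0,\pi])$. The kernel of $\mD$ is spanned by $1$ and $\cos\theta$, and our functions are even about the equator. Thus \eqref{C} gives
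\begin{equation}\label{Phi}
\Phi_{\tau\tau}+y\Phi_\tau+\zeta=\zeta(\tau,\tfrac\pi2).
\end{equation}
Put
\[
V:=\zeta-\Phi_{\theta\theta}+y\Phi_\tau=\zeta(\tau,\tfrac\pi2)-\Delta_0\Phi,\qquad \psi:=u+x\Phi_\tau .
\]
Both belong to $H^1_{\rm loc}(\R;C^0[0,\pi])$. With $\Delta_{\mathbb S}:=\pa_\theta^2+\cot\theta\,\pa_\theta$, one has
\begin{gather*}
\beta_\theta-\cot\theta\,d=(V-\Phi-y\Phi_\tau)_\theta,\qquad \zeta+\beta=2V+\Delta_{\mathbb S}\Phi-2y\Phi_\tau,\\
\beta_{\theta\theta}+2\cot\theta\,\beta_\theta-\cot\theta\,\zeta_\theta=\Delta_{\mathbb S}(V-y\Phi_\tau)-2\Phi_{\theta\theta}.
\end{gather*}
Insert these formulas in \eqref{A} and \eqref{B}. Use \eqref{Phi} to eliminate $\zeta$ from \eqref{A} and from $\dot m$, and simplify by \eqref{tov}. The result is that
\[
V_\tau+2x\psi\qquad\text{and}\qquad (\Delta_{\mathbb S}+2)V+2yV_\tau-2x\psi_\tau+2(x'+xy)\psi
\]
are independent of $\theta$.

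The poles are removable singularities, because $V$ is bounded. So we may project on the Legendre polynomial of even degree $l\ge2$. The coefficients satisfy $V_l'=-2x\psi_l$, and
\[
V_l''+\Big(y-\frac{2x'}x\Big)V_l'=(l^2+l-2)V_l .
\]
The constants $c_1,c_2$ contribute only to $l=0$, hence $|V_l|\le C_le^{\delta\tau}$. By \eqref{tov}, $y-2x'/x\le3y\le9$, while $l^2+l-2\ge4$. Lemma \ref{lem.tools}$(vi)$ gives $V_l=0$, and then $\psi_l=0$.

Thus $V$ and $\psi$ are independent of $\theta$. Consequently $\Phi_\theta$ is harmonic in $\R\times(0,\pi)$. It vanishes on the boundary and it is $O(e^{\delta\tau})$, so its sine series shows that it is zero. Hence $\Phi=0$, $\zeta=\beta=V$, and $u=\psi$.

\medskip
\emph{Fourth step}. We treat the radial variations. In case $(a)$, rescaling $t$ and translating $s$ give the variations
\begin{equation}\label{symm}
(u,\beta,\dot\kappa)=(1,1,1),\qquad (u,\beta,\dot\kappa)=(x,y,0).
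\end{equation}
Their limits $(c_1,c_2)$ at $-\infty$ are $(1,1)$ and $(x_*,y_*)$. These are linearly independent, and in both cases $n\dot\kappa=(n+2)c_1-2c_2$. After subtracting a combination of \eqref{symm}, we may therefore assume that $\dot\kappa=0$ and that $u,\beta,u',\beta'$ are $O(e^{\delta\tau})$ at $-\infty$. In case $(b)$ this holds by hypothesis.

In the fluid, $\dot E_1=\dot E_2=0$ now read
\[
u''+yu'+x\beta'=\tfrac{n+2}4\dot m+2z(\beta-u),\qquad \beta''+2y\beta'=\dot m,\qquad \dot m=m\big(2\beta-(n+2)u\big)-4zu .
\]
As $\tau\to-\infty$, the coefficients converge to their values at $O$ or at $P$. There the characteristic polynomials are, respectively,
\[
\lambda^2(\lambda+1)(\lambda+2)\qquad\text{and}\qquad\lambda(\lambda+2y_*)(\lambda^2+y_*\lambda+2).
\]
No root has positive real part. By Gronwall's inequality, $w=(u,\beta,u',\beta')$ satisfies $|w(\tau)|\le Ce^{\delta(\tau-\tau')/2}|w(\tau')|$ for $\tau'<\tau\ll0$. Letting $\tau'\to-\infty$, we get $w=0$ near $-\infty$, and hence throughout the fluid.

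In case $(a)$, $u,\beta,\beta'$ are continuous at $\tau=0$, and \eqref{B} gives $u'(0^+)=0$. So $w=0$ in vacuum as well. The original variation is thus a combination of \eqref{symm}. Its limit at $+\infty$ is $(0,0)$, whereas the limits of \eqref{symm} are $(1,1)$ and $(0,1)$. Hence it is zero.

In both cases $u=\beta=\zeta=\dot\kappa=0$. Then \eqref{eulerian} gives $(1-\chi+\chi x/x_0)\xi_1=0$, so $\xi_1=\dot\eta=0$, and finally $\xi_2=\xi_4=0$.
\end{proof}

\begin{proposition}\label{prop.inverse}
There exist $q_*\geq1$ and $C>0$ such that, for all $q\in[q_*,\infty]$, the operator $L_q:\bX\to\bY$ is invertible and $\|L_q^{-1}\|\le C$.
\end{proposition}

\begin{proof}
Let $\tilde\xi$ be $\xi$ without the terms $c_1\chi_-$, $c_2\chi_-$. Apply Lemma \ref{lem.tools}$(v)$ to the fourth line of \eqref{L}, and then Lemma \ref{lem.tools}$(iii)$ to the first three lines in turn. After absorbing the first order terms, we get
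\begin{equation}\label{apriori}
\|\xi\|_\bX\le C\Big(\|L_q\xi\|_\bY+|c_1|+|c_2|+\sum_{k=1}^3[\tilde\xi_k]_\delta\Big),
\end{equation}
uniformly in $q\in[1,\infty]$.

We claim that $\|\xi\|_\bX\le C\|L_q\xi\|_\bY$ for all large $q\le\infty$. Otherwise there are $q_i\to\infty$ and $\xi^i$ with $\|\xi^i\|_\bX=1$ and $L_{q_i}\xi^i\to0$. Along a subsequence the constants $c^i_k$ converge, and $\tilde\xi^i$ converges weakly on every bounded set. By Lemma \ref{lem.static}$(iii)$, the limit is in the kernel of $L_\infty$, so it is zero by Lemma \ref{lem.liouville}$(a)$. By \eqref{apriori} and local compactness, there are integers $j_i$, with $|j_i|\to\infty$, such that the first three components of
\[
e^{\delta|j_i|}\,\tilde\xi^i(\tau+j_i,\theta)
\]
are bounded below in $L^2(S_0)$. A subsequence converges, weakly on bounded sets, to a limit whose first three components are not all zero.

If $j_i\to+\infty$, these components solve $\mM_k\xi_k=0$ and are $O(e^{-\delta\tau})$, contrary to Lemma \ref{lem.tools}$(iv)$.

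If $j_i\to-\infty$, the limit is $O(e^{\delta\tau})$. By \eqref{cancel}, the constants contribute $O(e^{2\delta\tau})$ to $L_{q_i}\xi^i$, and this disappears after rescaling. By Lemma \ref{lem.static}$(iii)$, the limit solves $L\xi=0$ on the background $O$, $P$, or a translate of $\mB$. This contradicts Lemma \ref{lem.tools}$(iv)$ in the first case, and Lemma \ref{lem.liouville}$(b)$ in the other two. The claim follows.

Now fix a large finite $q$. In \eqref{L}, drop the omitted terms, replace $\Delta_1\xi_1$ and $\Delta_2\xi_2$ by $\mM_1\xi_1$ and $\mM_2\xi_2$, and replace the third line by $\mM_3\xi_3$. The resulting operator is triangular, and it is invertible by Lemma \ref{lem.tools}$(iv)$, $(v)$. It differs from $L_q$ by a finite rank operator and by terms of order at most one in $\xi_1,\xi_2,\xi_3$, with coefficients tending to zero as $|\tau|\to\infty$. This difference is compact. So $L_q$ has index zero, and it is invertible by the claim.

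Finally, given $\phi\in\bY$, any local weak limit of the bounded family $L_q^{-1}\phi$, as $q\to\infty$, solves $L_\infty\xi=\phi$. So $L_\infty$ is onto as well.
\end{proof}

\section{Analysis of the rotating stars}\label{sec.stars}

\begin{proposition}\label{prop.series}
There exist $\e_1,\Om_*,C>0$ such that, for $q\in[q_*,\infty]$ and $|\Om|<\Om_*$, the equation $\mF_q(\xi,\Om)=0$ has exactly one solution with $\|\xi\|_\bX\le\e_1$. It is given by a convergent series
\[
\xi=\sum_{j\ge1}\Om^j\xi^{(j)},\qquad \|\xi^{(j)}\|_\bX\le C^j .
\]
The component $\xi_3$ is odd in $\Om$, and the others are even. For fixed $\Om$, the constants $c_1,c_2$ depend continuously on $q$, and so does $\xi$ in $(C^1_{\rm loc})^3\times C^0_{\rm loc}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem.analytic}, Cauchy's estimates and Proposition \ref{prop.inverse}, the map $\xi\mapsto\xi-L_q^{-1}\mF_q(\xi,\Om)$ is a contraction of a ball $\|\xi\|_\bX\le\e_1$ for all complex $|\Om|<2\Om_*$, with $\e_1,\Om_*$ independent of $q$. Its fixed point is holomorphic and bounded in $\Om$, and real for real $\Om$. This gives the series. The reduced system is invariant under $(\xi_3,\Om)\mapsto(-\xi_3,-\Om)$, so uniqueness gives the parity.

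Let $q_i\to q$. A subsequence of the solutions has convergent constants $c_k$, and converges weakly on bounded sets. By Lemma \ref{lem.tools}$(i)$ it also converges in $(C^1_{\rm loc})^3\times C^0_{\rm loc}$. The equations are linear in the highest derivatives, so the limit solves $\mF_q(\xi,\Om)=0$. It lies in the same ball, and uniqueness gives the continuity.
\end{proof}

\begin{lemma}\label{lem.star}
For real $\Om$, after reducing $\Om_*$, the solution in Proposition \ref{prop.series} defines a star if $q<\infty$. If $q=\infty$, the same properties hold in $r>0$.
\end{lemma}

\begin{proof}
\emph{Einstein's equations}. Extend $Y$ to $\tau>0$ by solving $E_4=0$. The map $(\tau,\theta)\mapsto(\tau+\eta,\theta)$ is a diffeomorphism of class $C^1\cap H^2_{\rm loc}$, and the surface is $s=h(\theta):=\eta(0,\theta)$. In the variables $(s,\theta)$, the fields have the regularity required in Lemma \ref{lem.constraints}. The function $f$ vanishes for the static solution, so the proof of Lemma \ref{lem.analytic} gives $\|f\|_{L^2(S_j)}\le Ce^{\delta j}$ for $j\ll0$. Hence $f=Q=E_0=0$. On the axis, $Y_s=0$ and $Y\to0$ as $s\to-\infty$. Therefore
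\begin{equation}\label{axis}
Y=0\quad\text{and}\quad Z=b\quad\text{on the axis.}
\end{equation}

\emph{Regularity for $r>0$}. A symmetric function can be read as an axisymmetric function on $\R^{k+2}\setminus\{0\}$, where the Laplacian is $r^{-2}(\Delta_k+k\pa_s)$. Membership in a local H\"older class does not depend on $k$, and neither does membership in $W^{2,\ell}_{\rm loc}$ for all finite $\ell$. By \eqref{Ek}, the functions $Z-s$, $U$, $b-s$, $\omega$ have locally bounded Laplacians in dimensions $2,3,4,5$, respectively. For the last three, which are $C^1$, the axis is removable. So all four are in $W^{2,\ell}_{\rm loc}$ for every $\ell$, and by Schauder theory they are smooth off the surface.

With $\varpi=r\sin\theta$ and $x_3=r\cos\theta$, the metric is
\begin{align*}
g=-e^{2U}dt^2&+e^{2(b-s-U)}\big[\varpi^2(d\varphi-\omega dt)^2+d\varpi^2+dx_3^2\big]\\
&+e^{-2U}\big(e^{2(Z-s)}-e^{2(b-s)}\big)(d\varpi^2+dx_3^2).
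\end{align*}
The last coefficient is even in $\varpi$, and it vanishes at $\varpi=0$ by \eqref{axis}. Hence the Cartesian components of $g$ are smooth off the surface. By Hardy's inequality they are in $W^{2,\ell}_{\rm loc}$ across it.

\emph{Improved decay}. Consider the end $\tau\to+\infty$ and, if $q<\infty$, also the end $\tau\to-\infty$. There $\mM_k\xi_k$ is a sum of terms that are $O(e^{-|\tau|})$, and of terms that are at least quadratic in $\nabla\xi_1,\nabla\xi_2,\xi_3,\nabla\xi_3$. After a cut-off, Lemma \ref{lem.tools}$(iv)$ improves a decay exponent $\gamma$ to any $\gamma'<1$ with $\gamma'\le2\gamma$. So $\tilde\xi_1,\tilde\xi_2,\xi_3$ and their gradients are $O(e^{-\gamma|\tau|})$ at these ends, for every $\gamma<1$.

\emph{The centre, for $q<\infty$}. The functions $Z-s,U,b-s$ are bounded near $r=0$, and their Euclidean Laplacians are $O(r^{2\gamma-2})$. So they extend to $W^{2,\ell}$ functions for all $\ell$. Then $\Om-\omega=O(r^{\gamma-1})$ solves a linear elliptic equation with bounded coefficients in a punctured ball of $\R^5$, and its singularity is removable too. Schauder theory gives smoothness of the four functions, and hence of $g$.

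\emph{Infinity}. In vacuum, $e^{b-s}$ is harmonic in $\R^4$, so it equals $B+O(r^{-2})$ for some $B>0$. The Euclidean Laplacian of $U$ is $O(r^{-2-2\gamma})$, whence $U=O(r^{-1})$. That of $\omega$ is then $O(r^{-4-\gamma})$, whence $\omega=O(r^{-2})$. From $f=0$ and \eqref{axis} we get $Y=O(r^{-2})$. Interior estimates give the bounds for the derivatives. Replacing $r$ by $Br$, we obtain the required asymptotics.
\end{proof}

The next lemma concerns only the static solutions. Let $\Gamma(q):=\sup_{\tau\le0}\Lm^{-1}$, and note that $\nu=2/n-1$.

\begin{lemma}\label{lem.Gamma}
If $\alpha\ge1$, then $\Gamma$ is bounded on $[1,\infty]$. If $\alpha<1$, then $\Gamma(\infty)=\infty$, $\Gamma(q)^2\le Cq^\nu$ for $q\ge1$, and $q^\nu/\Gamma(q)^2$ has a limit $K\in(0,\infty)$ as $q\to\infty$. If $\alpha=0$, then $K=8\pi\rho_0^2/9$, and for finite $q$ the function $\Lm$ is a multiple of $\cosh(\tau-\tau_q)$ in the fluid, for some $\tau_q$.
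\end{lemma}

\begin{proof}
By \eqref{bernoulli}, for $\tau\le0$,
\[
\Lm^{-2}=R^2e^{-2U_0}=\frac{e^{-2\kappa_0}\rho_0^{-2/n}}{16\pi}\,(4z+nm)\,(\rho+p)^\nu .
\]
If $\alpha\ge1$, then $\nu\le0$, and this is bounded. Let $\nu>0$. For $q=\infty$ the expression is unbounded. For finite $q$ one has $\rho+p=(\rho_0+nq)\exp(-n\int_{-\infty}^\tau x)$. The exponential factor is decreasing, and along $\mB$ it tends to zero. Hence $\Gamma(q)^2\le Cq^\nu$, and Lemma \ref{lem.static}$(iii)$ gives
\[
\frac{\Gamma(q)^2}{q^\nu}\longrightarrow\frac{n^{1+\nu}e^{-2\kappa_0(\infty)}\rho_0^{-2/n}}{16\pi}\ \sup_\mB\Big\{m\exp\Big(-n\nu\int_{-\infty}^\tau x\Big)\Big\}=:\frac1K .
\]

Let $\alpha=0$. By Lemma \ref{lem.static}$(iv)$ and \eqref{tov}, the function $w=y-2x=-\Lm'/\Lm$ solves $w'=w^2-1$. Thus $w=-\tanh(\tau-\tau_q)$ for finite $q$, and $w=-1$ for $q=\infty$. In the latter case $x=\sigma+1$, and $m(0)=0$ gives $\sigma(0)=1/3$. In the Schwarzschild exterior $e^{U_0}=\sigma$, so $e^{-2\kappa_0(\infty)}=9$. On $\mB$ one has $m=4x$ and $\exp(-\int_{-\infty}^\tau x)=1-x/2$, with $x$ running through $(0,2)$. The supremum is $2$, and $1/K=9/(8\pi\rho_0^2)$.
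\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{thm.ergo}, \ref{thm.series}}]
Let $g_{q,\Om}$ be given by Lemma \ref{lem.star}. All the error terms below are uniform in $q$, and we reduce $\Om_*$ when needed.

Theorem \ref{thm.series}$(i)$, and the convergence in $(iii)$, follow from Proposition \ref{prop.series}, \eqref{unknowns} and \eqref{F.formula}. By \eqref{bernoulli}, the pressure of $g_{\infty,\Om}$ tends to infinity at the centre, while for finite $q$
\[
\rho_0+np_c=(\rho_0+nq)\,e^{2(c_1-c_2)},\qquad c_1,c_2=O(\Om^2).
\]
This proves Theorem \ref{thm.series}$(ii)$. Since $p_c$ is continuous in $q$, for each $\Om$ it takes every value in $[p_*,\infty)$, where $p_*:=2q_*$. These are the stars of Theorem \ref{thm.ergo}.

By parity, $\|\eta\|_{H^{2,1}}=O(\Om^2)$, so $\|h\|_{C^1}=O(\Om^2)$. The Komar integrals over the sphere $s=5$ give $J=O(|\Om|)$ and $M=M_0(q)+O(|\Om|)$. The static mass $M_0$ is positive and continuous on $[q_*,\infty]$, so $|J|\le C|\Om|M^2$.

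By \eqref{unknowns} and \eqref{F.formula},
\begin{equation}\label{Fomega}
F\omega=\sin\theta\,\big(\Om\chi_-\Lm^{-1}-\xi_3\big)\,e^{(b-b_0)-2(U-U_0)} .
\end{equation}
This is $O(|\Om|)$ for $\tau\ge-3$. So $\mE$ lies in the fluid, which completes Theorem \ref{thm.ergo}$(i)$. Moreover, for $\Om\neq0$,
\[
\sup|F\omega|=|\Om|\,\Gamma(q)\big(1+O(\Om^2)\big)+O(|\Om|).
\]
The ergoregion is nonempty exactly when this exceeds $1$. Since $p_c=q(1+O(\Om^2))$, Lemma \ref{lem.Gamma} gives Theorem \ref{thm.ergo}$(ii)$ and $(iv)$, the value of $K$ in $(iii)$, and the last assertion of Theorem \ref{thm.series}$(iii)$.

It remains to find the shape of $\mE\ne\emptyset$ when $\alpha=0$ and $q<\infty$. Let $I:=\{\tau\le-3:\Lm\le2|\Om|\}$. This is a compact interval, and by \eqref{Fomega} one has $|F\omega|<1$ outside $I$ and at its endpoints. On $I\times(0,\pi)$,
\[
\log|F\omega|=\mathrm{const}+\log\sin\theta-\log\cosh(\tau-\tau_q)+H,\qquad
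H:=\xi_2-2\xi_1+\log(1-\Lm\xi_3/\Om).
\]
For $\tau\le-2$, the equations $E_0=\dots=E_3=0$ form a semilinear elliptic system for $(Z-b_0,\xi_1,\xi_2,\xi_3)$, whose coefficients are smooth uniformly in $q$, see \eqref{F.formula} and \eqref{cancel}. The interior estimates used in Lemma \ref{lem.star} thus bound $\xi_1,\xi_2,\xi_3$ uniformly in $C^3(\{\tau\le-3\})$. Their $C^1$ norms are $O(|\Om|)$. By interpolation, $\|H\|_{C^2(I\times\mathbb T)}=O(|\Om|^{1/2})$.

Hence $\log|F\omega|$ is strictly concave in $\theta$, even about the equator, and tends to $-\infty$ at the poles. On the equator it increases for $\tau\le\tau_q-1$, is strictly concave for $|\tau-\tau_q|\le1$, and decreases afterwards. The set where it is positive is therefore
\[
\{\tau\in I',\ |\theta-\tfrac\pi2|<\vartheta(\tau)\},
\]
for an open interval $I'\subset I$ and a continuous function $\vartheta:I'\to(0,\frac\pi2)$. This is an open disc away from the axis, and its rotation about the axis is a solid torus.
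\end{proof}

\section{Appendix}\label{sec.app}

\begin{proof}[\textbf{Proof of Lemma \ref{lem.tools}}]
$(i)$ The space $H^1(\mathbb T)$ is an algebra, and $A(S_j)\subset C^{1/2}([j,j+1];H^1(\mathbb T))$. The claims follow from the Leibniz rule and the Arzel\`a-Ascoli theorem.

$(ii)$ Near $\theta=0$ one has $f_\theta(\tau,\theta)/\theta=\int_0^1f_{\theta\theta}(\tau,\lambda\theta)\,d\lambda$. Apply Minkowski's inequality, and argue likewise near $\theta=\pi$.

$(iii)$ The first inequality is Ehrling's lemma for the compact embedding $H^{2,1}(S_j)\subset H^{1,1}(S_j)$. For the second, let $f$ be smooth, symmetric and compactly supported, and put $w=f_\theta/\sin\theta$. Integration by parts over $\R\times(0,\pi)$ gives
\begin{align*}
\int f_{\theta\theta}\,\Delta_kf&=\int f_{\tau\theta}^2+f_{\theta\theta}^2+\tfrac k2w^2,\\
\int f_{\theta\theta\theta}\,\pa_\theta\Delta_kf&=\int f_{\tau\theta\theta}^2+f_{\theta\theta\theta}^2+\tfrac k2(3w_\theta^2+w^2).
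\end{align*}
So $\|\Delta_kf\|_{H^{0,1}}$ controls $f_{\tau\theta}$, $f_{\theta\theta}$ and $\cot\theta f_\theta$ in $H^{0,1}$, and then also $f_{\tau\tau}$. By density and a cut-off in $\tau$,
\[
\|f\|_{H^{2,1}(S_j)}\le C\sum_{|i-j|\le1}\big(\|\Delta_kf\|_{H^{0,1}(S_i)}+\|f\|_{H^{1,1}(S_i)}\big)
\]
for all $f\in\mX_\gamma$. Take the weighted supremum, and absorb the last term by the first inequality.

$(iv)$ The eigenfunctions of $\pa_\theta^2+k\cot\theta\,\pa_\theta$ are polynomials of degree $l$ in $\cos\theta$, with eigenvalue $-l(l+k)$. They form an orthogonal basis of $L^2(\sin^k\theta\,d\theta)$. On the $l$-th mode the characteristic exponents of $\mM_k$ are $l$ and $-l-k$ for $k=1,2$, and $l+1$ and $-l-2$ for $k=3$. They are integers, which gives the vanishing statement and the injectivity.

To solve $\mM_kf=\phi$, suppose first that $\phi$ is a trigonometric polynomial in $\theta$. For $l=0$ and $k=1,2$, set
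\[
f'(\tau)=\int_{-\infty}^\tau e^{-k(\tau-\tau')}\phi(\tau')\,d\tau',\qquad f(+\infty)=0,
\]
which defines an element of $\hat\mX_\gamma$. Every other mode is solved by convolution with a kernel bounded by $e^{-|\tau|}$. By orthogonality and Minkowski's inequality, the sum of these other modes satisfies $[f]_\gamma\le C\|\phi\|_{\mY_\gamma}$. Then $(iii)$ bounds it in $\mX_\gamma$, independently of the degree. A general $\phi$ is treated by Fourier truncation in $\theta$ and a local weak limit.

$(v)$ The inverse is $\phi\mapsto\int_{-\infty}^\tau\exp\big(-\int_{\tau'}^\tau G\big)\phi(\tau',\theta)\,d\tau'$. Multiplication by the exponential has norm at most $C(1+\tau-\tau')$ on $H^1(\mathbb T)$, and this is integrable against the weight. The kernel is trivial because $G\ge0$.

$(vi)$ The function $\phi=1+e^{\tau/4}$ satisfies $\phi''+a_1\phi'-a_0\phi\le0$. So $w=f/\phi$ solves $w''+(a_1+2\phi'/\phi)w'=cw$ with $c\ge0$. Since $w\to0$ at both ends, the maximum principle gives $w=0$.
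\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem.static}}]
\emph{The equilibria}. From \eqref{tov}, $m'=m(2y-(n+2)x)-4xz$. In the variables $(x,m,z)$, the linearization at $O$ is diagonalizable, with eigenvalues $-1,2,2$. The solutions on its unstable manifold are therefore continuously parametrized by $\lim_{\tau\to-\infty}e^{-2\tau}(m,z)$. The value $(1,\rho_0/4q)$ gives the star with central pressure $q$, and $(1,0)$ gives $\mB$. This proves the convergence to $\mB$ in $(iii)$.

At $P$, the linearization within the plane $z=0$ has trace $-y_*$ and determinant $2$, and the third eigenvalue is $2(y_*-x_*)>0$. So $P$ is hyperbolic. The orbit $q=\infty$ is the branch of its unstable manifold in $z>0$.

\emph{The bounds}. Consider any of these orbits as long as $m>0$, with $\rho=\alpha p$ in the case of $\mB$. Then $(e^{b_0}x)'>0$, so $x>0$ and $\rho$ is nonincreasing. From \eqref{tov},
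\[
\big(R(1-\sigma^2)\big)'=8\pi\rho R^2R',\qquad
x'=x(2\sigma-x)-\tfrac32\big(1-\sigma^2-\tfrac{8\pi}3\rho R^2\big).
\]
While $\sigma=R'/R>0$, the first identity gives $1-\sigma^2\ge\frac{8\pi}3\rho R^2$, with equality if $\alpha=0$. Hence $\sigma\le1$, $z\le\frac32$, and $x'\le x(2-x)$. Since $x_*\le2$, we get $x\le2$. Now $m=2(\sigma^2+2\sigma x-1)\ge0$ keeps $\sigma\ge\sqrt5-2>\frac15$. This proves $(iv)$ and the bounds on $x,y,m$.

Moreover $z'\ge\frac25z$. So every orbit with $z>0$ reaches $m=0$, and it does so transversally, because there $m'=-4xz$. The bound on $z$ and the rate at $P$ follow. In vacuum $x'=-xy$ and $y^2=1+x^2$, which completes $(i)$.

\emph{The orbit $\mB$}. Its limit set is compact and invariant. The curve $\{m=0,\ y>0\}$ is the stable manifold of the saddle $O$. On it $x'=-xy$, so it contains no bounded complete orbit other than $O$. If the limit set contained $O$, it would contain another point of this curve, since $\mB$ does not lie on it. Hence the limit set is contained in the convex region $\{m>0,\ y>0\}$. There the planar vector field divided by $m$ has divergence $-y/m<0$, so there are no periodic orbits. By the Poincar\'e-Bendixson theorem, the limit set contains an equilibrium. The only one with $m>0$ and $x\ge0$ is $P$, which is a sink in the plane. This proves $(ii)$.

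\emph{The limit $q\to\infty$}. For large $q$, the orbit follows $\mB$ until it is as close to $P$ as we wish. By the Grobman-Hartman theorem it then follows the unstable manifold of $P$. Thus the orbits, stopped at $m=0$, converge in the Hausdorff distance to the union of $O$, $\mB$, $P$ and the singular orbit. By transversality their endpoints converge, and this gives the continuity at $q=\infty$. The continuity at finite $q$ follows from transversality in the same way. Finally, by \eqref{bounds}, any limit of translates with $\tau_i\to-\infty$ is a complete orbit in that union with $z=0$. So it is $O$, $P$, or a translate of $\mB$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} E.\ Ames, H.\ Andr\'easson, \emph{Stationary solutions of the axially symmetric Einstein-Vlasov system: present status and open problems}, arXiv:2310.00776.

\bibitem{AKR} H.\ Andr\'easson, M.\ Kunze, G.\ Rein, \emph{Rotating, stationary, axially symmetric spacetimes with collisionless matter}, Comm.\ Math.\ Phys.\ 329 (2014), 787-808.

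\bibitem{BJL} P.\ Baldi, V.\ Julin, D.A.\ La Manna, \emph{On the Dirichlet-Neumann operator for nearly spherical domains}, arXiv:2603.27865.

\bibitem{BGSM} S.\ Bonazzola, E.\ Gourgoulhon, M.\ Salgado, J.A.\ Marck, \emph{Axisymmetric rotating relativistic bodies: a new numerical approach for ``exact'' solutions}, Astron.\ Astrophys.\ 278 (1993), 421-443.

\bibitem{BI} E.M.\ Butterworth, J.R.\ Ipser, \emph{On the structure and stability of rapidly rotating fluid bodies in general relativity. I}, Astrophys.\ J.\ 204 (1976), 200-223.

\bibitem{CM} S.\ Chandrasekhar, J.C.\ Miller, \emph{On slowly rotating homogeneous masses in general relativity}, Mon.\ Not.\ R.\ Astron.\ Soc.\ 167 (1974), 63-79.

\bibitem{Friedman} J.L.\ Friedman, \emph{Ergosphere instability}, Comm.\ Math.\ Phys.\ 63 (1978), 243-255.

\bibitem{Hartle} J.B.\ Hartle, \emph{Slowly rotating relativistic stars. I. Equations of structure}, Astrophys.\ J.\ 150 (1967), 1005-1029.

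\bibitem{Heilig} U.\ Heilig, \emph{On the existence of rotating stars in general relativity}, Comm.\ Math.\ Phys.\ 166 (1995), 457-493.

\bibitem{HRU} J.M.\ Heinzle, N.\ R\"ohr, C.\ Uggla, \emph{Dynamical systems approach to relativistic spherically symmetric static perfect fluid models}, Class.\ Quantum Grav.\ 20 (2003), 4567-4586.

\bibitem{Makino.spiral} T.\ Makino, \emph{On the spiral structure of the $(R,M)$-diagram for a stellar model of the Tolman-Oppenheimer-Volkoff equation}, Funkcial.\ Ekvac.\ 43 (2000), 471-489.

\bibitem{Makino} T.\ Makino, \emph{On slowly rotating axisymmetric solutions of the Einstein-Euler equations}, arXiv:1705.07392; \emph{On the axisymmetric metric generated by a rotating perfect fluid with the vacuum boundary}, arXiv:2008.13179.

\bibitem{MRV} M.\ Mars, B.\ Reina, R.\ Vera, \emph{Existence and uniqueness of compact rotating configurations in GR in second order perturbation theory}, arXiv:2007.12552.

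\bibitem{MAKNP} R.\ Meinel, M.\ Ansorg, A.\ Kleinw\"achter, G.\ Neugebauer, D.\ Petroff, \emph{Relativistic Figures of Equilibrium}, Cambridge University Press, 2008.

\bibitem{Moschidis} G.\ Moschidis, \emph{A proof of Friedman's ergosphere instability for scalar waves}, Comm.\ Math.\ Phys.\ 358 (2018), 437-520.

\bibitem{PR} F.\ Pacard, T.\ Rivi\`ere, \emph{Linear and Nonlinear Aspects of Vortices}, Birkh\"auser, 2000.

\bibitem{RW} T.\ Regge, J.A.\ Wheeler, \emph{Stability of a Schwarzschild singularity}, Phys.\ Rev.\ 108 (1957), 1063-1069.

\bibitem{SC} B.F.\ Schutz, N.\ Comins, \emph{On the existence of ergoregions in rotating stars}, Mon.\ Not.\ R.\ Astron.\ Soc.\ 182 (1978), 69-76.

\bibitem{TRSSU} A.\ Tsokaros, M.\ Ruiz, L.\ Sun, S.L.\ Shapiro, K.\ Ury\=u, \emph{Dynamically stable ergostars exist: general relativistic models and simulations}, arXiv:1907.03765.

\end{thebibliography}
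\end{document}
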